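# A prime number theorem for smooth skew products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kanigowski, Lemańczyk and Radziwiłł proved that every orbit of a uniquely ergodic analytic skew product on $\mathbb T^2$ with zero-mean cocycle is equidistributed at prime times. They asked whether this holds for $C^\infty$ cocycles. We prove that it does. The theorem allows cocycles of any degree, base tori of any dimension, and nontrivial bundles such as the Heisenberg nilmanifold. The proof rests on a bilinear estimate with a power saving.

## 1. Introduction

Let $\Omega:\mathbb R^d\times\mathbb R^d\to\mathbb R^m$ be bilinear with integer coefficients. Give $G=\mathbb R^d\times\mathbb R^m$ the group law
$$(x,y)(x',y')=(x+x',\,y+y'+\Omega(x,x')),$$
and put $\Gamma=\mathbb Z^d\times\mathbb Z^m$ and $X=G/\Gamma$. For $\alpha\in\mathbb R^d$ and continuous $h:\mathbb T^d\to\mathbb T^m$, define
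$$T\big((x,y)\Gamma\big)=(\alpha,h(x))\,(x,y)\Gamma .$$
Write $h(x)=\mathsf Lx+h_0(x)$, where $\mathsf L$ is an integer matrix and $h_0:\mathbb T^d\to\mathbb R^m$.

For $\Omega=0$ these are the torus skew products $(x,y)\mapsto(x+\alpha,y+h(x))$. For $d=2$, $m=1$ and $\Omega(x,x')=x_1x_2'-x_2x_1'$ they are the Heisenberg skew products of Litman and Wang [LW].

### Previous results

Equidistribution of every orbit at prime times is due to Vinogradov for irrational rotations and to Green and Tao [GT2] for ergodic nilsystems on connected nilmanifolds. This covers smooth $h$ when $\alpha$ is Diophantine, since $h_0$ is then cohomologous to a constant.

For arbitrary irrational $\alpha$, the best result I know is that of Kanigowski, Lemańczyk and Radziwiłł [KLR]. It treats uniquely ergodic $T$ with $d=m=1$, $\Omega=0$, $\mathsf L=0$, and $h_0$ **analytic** of mean zero. They show that the conclusion can fail for continuous cocycles, and they state the $C^\infty$ case as an open question. They also ask whether finite smoothness suffices for all $\alpha$ under GRH. Kanigowski [K] treated certain smooth flows on $\mathbb T^2$.

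More is known about Möbius disjointness. On $\mathbb T^2$ it holds for $C^{1+\varepsilon}$ cocycles [dF], following [LS, W, HWY] among others. It holds for Lipschitz Heisenberg skew products over minimal rotations [LW]. Logarithmically averaged results appear in [FH, HTX]. These results give no information about primes.

### New results

Put $\nu_k(n)=\frac{k}{\varphi(k)}1_{(n,k)=1}$, $W(z)=\prod_{p\le z}p$ and $\Lambda_z=\nu_{W(z)}$.

**Theorem A.** *Let $h$ be $C^\infty$ and let $\alpha$ be arbitrary. For every $f\in C(X)$,*
$$\lim_{w\to\infty}\ \limsup_{N\to\infty}\ \sup_{\mathbf x\in X}\Big|\frac1N\sum_{n\le N}\big(\Lambda(n)-\Lambda_w(n)\big)f(T^n\mathbf x)\Big|=0 .$$

Define the shear of $T$ by $\mathcal Sv=\mathsf Lv+\Omega(\alpha,v)-\Omega(v,\alpha)$.

**Corollary B.** *Let $h$ be $C^\infty$.*

*(a) If $T$ is uniquely ergodic, then for every $f\in C(X)$, uniformly in $\mathbf x\in X$,*
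$$\frac1N\sum_{p\le N}f(T^p\mathbf x)\log p\longrightarrow\int_X f .$$

*(b) This conclusion holds whenever $1,\alpha_1,\dots,\alpha_d$ are rationally independent and $\mathcal S:\mathbb R^d\to\mathbb R^m$ is onto. In particular, it holds for all smooth skew products of nonzero degree on $\mathbb T^2$, and all smooth Heisenberg skew products, over minimal rotations.*

Part (a) answers the $C^\infty$ question of [KLR]. Theorem A and Corollary B are unconditional. The next theorem uses the following statement.

**(Z)** There is $\sigma_0<1$ such that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>\sigma_0$.

GRH implies (Z), and (Z) with $\sigma_0=7/8$ is Theorem 1.1 of the recent preprint [O]; see also [L]. I keep it as an explicit hypothesis.

**Theorem C.** *Assume (Z). There is $K=K(d,\sigma_0)$ such that Theorem A and Corollary B hold for all $h\in C^K$. For such $h$ and every $\alpha$, the map $T$ also satisfies Sarnak's conjecture. More precisely, for $f$ in a dense subspace of $C(X)$,*
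$$\sup_{\mathbf x}\Big|\sum_{n\le N}\mu(n)f(T^n\mathbf x)\Big|\ll N^{1-c},\qquad c=c(d,\sigma_0)>0 .$$

This answers the finite-smoothness question of [KLR]. The value of $K$ is very large, and the optimal regularity remains open.

### Method

Litman and Wang pass to the pair $(T^p,T^q)$ and show that the difference of its two cocycles is stretched: the two contributions cannot cancel. A similar difference appears in our Type II sums, for $(T^{a_1},T^{a_2})$ with $a_1,a_2$ as large as $N^{2/3}$.

We measure stretching with a derivative of high order. Where the difference phase is stretched, van der Corput's method saves a power of $N$. Where it is not, the orbit is locally $n^{it}$ times a nilsequence of bounded degree, and the results of Green and Tao apply. The first-order topological stretching of [F, LW] gives Corollary B(b).

The role of $n^{it}$ is as in [MS], and the treatment of an exceptional zero is in the spirit of [TT].

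**Notation.** We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance to $\mathbb Z$, and $n\sim N$ for $N<n\le2N$. For integer vectors, $|l|$ is the sup norm. The vector of all partial derivatives of order $r$ is $\nabla^r$. Throughout, $N$ is large.

## 2. Preliminaries

### 2.1. The sequences

Let $\xi\in\mathbb Z^m$, and let $V$ be smooth, 1-bounded and supported in a cube of side $1/2$ in $\mathbb R^d$. The functions
$$f(x,y)=\sum_{k\in\mathbb Z^d}V(x-k)\,e\big(\xi\cdot(y-\Omega(x,k))\big)\tag{2.1}$$
are right $\Gamma$-invariant. They span a dense subspace of $C(X)$, by a partition of unity on the base and Fourier approximation in the fibre.

Put $g=\xi\cdot h_0$ and $g_n(x)=\sum_{0\le j<n}g(x+j\alpha)$. Iterating $T$ shows that $f(T^n\mathbf x)$ has the form
$$F(n)=\sum_{k\in\mathbb Z^d}V(x+n\alpha-k)\,e\big(\mathcal Q(n,k)+g_n(x)\big),\tag{2.2}$$
where $\mathcal Q$ is a real polynomial of degree at most 2.

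Fix $V$ and $g$, and let $\mathcal F$ be the family (2.2) with $\alpha,x,\mathcal Q$ arbitrary. It is closed under forward shifts and under multiplication by linear phases. All estimates below are uniform over $\mathcal F$.

**Lemma 1.** *Let $g\in C^K$, $M,H\ge2$ and $M^{K-d}\ge H^2$. There is a real trigonometric polynomial $\Psi$, with frequencies $|l|\le M$ and $\sum|\hat\Psi(l)|\ll H^3$, such that*
$$g_n(x)=\Psi(x+n\alpha)-\Psi(x)+\lambda_xn+O(1/H)\qquad(0\le n\le2H)$$
*for some real $\lambda_x$.*

*Proof.* The frequencies $|l|>M$ contribute $O(HM^{d-K})$. If $\|l\cdot\alpha\|\le H^{-3}$, then $\sum_{j<n}e(jl\cdot\alpha)=n+O(1/H)$, and these frequencies give the linear term. For the others put $\hat\Psi(l)=\hat g(l)/(e(l\cdot\alpha)-1)$. ∎

### 2.2. Type I and Type II seminorms

For $f$ supported on $(N,2N]$, define
$$\|f\|_{I}=\frac1N\max_{\mathcal P}\sum_{a\le N^{2/3}}\Big|\sum_{b:\,ab\in\mathcal P}f(ab)\Big|,\qquad
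\|f\|_{II}=\frac1N\sup\Big|\sum_{a\sim A}\sum_b\xi_a\zeta_bf(ab)\Big| .$$
The maximum is over arithmetic progressions. The supremum is over $N^{1/3}\le A\le2N^{2/3}$ and 1-bounded coefficients. Put $\|f\|_*=\|f\|_I+\|f\|_{II}$.

Vaughan's identities [IK, §13.4] and the divisor bound give
$$\Big|\sum\Lambda f\Big|+\Big|\sum\mu f\Big|\le N^{1+o(1)}\|f\|_*,\qquad \|f\|_*\le N^{-1+o(1)}\sum|f| .\tag{2.3}$$
Multiplication by $n^{it}$ preserves $\|\cdot\|_{II}$.

### 2.3. Diophantine vectors

Call $\gamma\in\mathbb R^k$ *$(Z,B)$-Diophantine* if $\|l\cdot\gamma\|\ge Z/B$ for all integer vectors with $0<|l|\le Z$. We allow $k=0$, and we always have $Z\le B$.

For such $\gamma$, an interval $I\subset[0,2B]$, a box $U\subset[0,1)^k$ and $q\le Z^{1/2}$,
$$\#\{b\in I:\ b\equiv b_0\ (q),\ \{b\gamma\}\in U\}=|I||U|/q+O(BZ^{-1/2}).\tag{2.4}$$
This follows from the Erdős–Turán–Koksma inequality with frequency cutoff $Z/q$, since each geometric sum that occurs is $O(B/Z)$.

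**Lemma 2.** *Let $\beta\in\mathbb R^{d'}$ be $(Y,N)$-Diophantine, with $d'\le d$ and $Y\le N^{1/3}$. Put $Z=Y^{1/(2d+2)}$ and let $1/2\le A\le2N^{2/3}$.*

*(a) The vector $a\beta$ is $(Z,N/A)$-Diophantine for all but $O(A/Z)$ integers $a\sim A$.*

*(b) If $A\ge N^{1/3}$, then $(a_1\beta,a_2\beta)$ is $(Z,N/A)$-Diophantine for all but $O(A^2/Z)$ pairs $a_1,a_2\sim A$.*

*Proof.* If $2AZ\le Y$, then (a) holds with no exceptions and (b) does not arise. So assume $2AZ>Y$.

Fix $0<|l|\le Z$ and put $\theta=l\cdot\beta$. By Dirichlet's theorem, the least $q$ with $\|q\theta\|<Y/N$ satisfies $q\le N/Y$. The hypothesis on $\beta$ forces $q>Y/Z$. Split the range of $a$ into blocks of length $q$. For any $\theta'$, the number of $a\sim A$ with $\|a\theta+\theta'\|<ZA/N$ is then
$$\ll(1+A/q)(1+qZA/N)\ll AZ/Y .$$
For (a), sum over $l$. For (b), sum over the $O(Z^{2d})$ nonzero pairs $(l_1,l_2)$, applying the bound in a variable $a_i$ with $l_i\ne0$. ∎

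### 2.4. Bracket polynomials of bounded degree

**Lemma 3.** *There is $C=C(d,r)$ with the following property. Let $\log N\le D\le N^{1/C}$, $d'\le d$, and*
$$\psi(n)=\sum_{k\in\mathbb Z^{d'}}V_0(n\beta-k)\,e(\mathcal Q_0(n,k)).$$
*Here $\beta\in\mathbb R^{d'}$, $\mathcal Q_0$ is any real polynomial of degree less than $r$, and $V_0$ is 1-bounded, $D$-Lipschitz and supported in $(0,1)^{d'}$. Let $\mathcal P^*\subset(N,2N]$ be a progression of difference $q$ with at least $N/D$ elements.*

*Then there are a multiple $q'\le D^C$ of $q$, and a partition of $\mathcal P^*$ into consecutive segments $\mathcal P_j$ with at least $N/D^C$ elements each, such that*
$$\Big\|\psi1_{\mathcal P^*}-\sum_j\psi_j1_{\mathcal P_j}\Big\|_*\le N^{o(1)}/D .$$
*The function $\psi_j$ is obtained by averaging $\psi$ over each class modulo $q'$ in $\mathcal P_j$.*

*Proof.* We first realize $\psi$ on a fixed nilmanifold, in the spirit of [BL]. Let $G'$ consist of pairs $(v,P)$, where $v\in\mathbb R^{d'}$ and $P$ is a real polynomial on $\mathbb R^{d'}$ of degree less than $r$. The law is
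$$(v,P)(v',P')=(v+v',\,P(\cdot-v')+P').$$
This is a connected, simply connected nilpotent group. The pairs with integer entries and coefficients form a lattice $\Gamma'$. The function $\Phi(v,P)=\sum_kV_0(v-k)e(P(k))$ descends to $G'/\Gamma'$ and is $O(D)$-Lipschitz.

We have $\psi(n)=\Phi(\mathbf g(n)\Gamma')$, where $\mathbf g(n)=(n\beta,0)(0,\mathcal Q_0(n,\cdot))$. This is a product of sequences $a^{n^j}$ with $j\le r$. It is therefore polynomial for the filtration obtained by repeating each term of the lower central series $r$ times.

We now use two results of Green and Tao. The unsubscripted constants depend only on $d$ and $r$.

*Factorization* ([GT1, Theorem 1.19], applied as in [GT2, §2] with initial parameter $M_0=D$). For any fixed $B$ there are $M\in[D,D^{O_B(1)}]$ and $q^\circ\le M$ with the following property. On each progression in $[1,2N]$ of diameter $O(N/M^4)$ lying in one class modulo $q^\circ$, we have $\psi=\psi'+O(M^{-2})$. Here $\psi'$ is a nilsequence of bounded degree and dimension, with Lipschitz norm and rationality parameter $M^{O(1)}$. Its orbit on $[1,2N]$ is totally $\delta$-equidistributed, with $\delta=M^{-cB+O(1)}$.

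*Type I and II estimates* ([GT2, §3], the estimates proving Proposition 2.1 there). Let $\psi'$ be such a nilsequence, with Haar mean $\mathfrak m$, and suppose $\delta\ge N^{-c}$. For every progression $\mathcal P\subset(N,2N]$,
$$\|(\psi'-\mathfrak m)1_{\mathcal P}\|_*\le N^{o(1)}M^{O(1)}\delta^{c}.$$
Their Type II quantity is the box norm, which controls ours by two applications of Cauchy–Schwarz.

Take $q'=qq^\circ$, and cut $\mathcal P^*$ into segments of diameter $\asymp N/M^4$. Apply these results on each of the $M^{O(1)}$ resulting classes, with $B$ large. By total equidistribution, $\mathfrak m=\psi_j+O(M^{-2})$ on each class. Summing and using (2.3) proves the lemma. ∎

## 3. Stretching gives cancellation

**Lemma 4.** *For each $r\ge2$ there is $c_r\in(0,1)$ with the following property. Suppose $\lambda\le|f^{(r)}|\le2\lambda$ on an interval of length at most $J$, where $J\ge1$ and $f$ is real and smooth. Then, summing over that interval,*
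$$\sum_je(f(j))\ll_rJ\varepsilon^{c_r},\qquad\varepsilon=\max\big(\lambda,(\lambda J^r)^{-1}\big).$$

*Proof.* We may assume $\varepsilon<1$, so that $J^r\ge\varepsilon^{-2}$. The case $r=2$ is van der Corput's second derivative test.

For $r>2$ put $H=\min(J,\varepsilon^{1/2}/\lambda)$. Then $H\ge\varepsilon^{-1/r}$, $\lambda H\le\varepsilon^{1/2}$ and $\lambda HJ^{r-1}\ge\varepsilon^{-1/2}$. For $\varepsilon^{1/4}H\le k\le H$, the function $f(\cdot+k)-f$ satisfies the hypothesis of order $r-1$, with $\varepsilon$ replaced by at most $\varepsilon^{1/4}$. By van der Corput's inequality and induction, the squared modulus of the sum is $O\big(J^2(H^{-1}+\varepsilon^{1/4}+\varepsilon^{c_{r-1}/4})\big)$. ∎

Let $Z\le N^{1/10}$ be a fixed positive power of $N$. Define $\eta$ and fix an integer $r$ so that
$$\eta=Z^{-1/(8d+8)},\qquad r\ge20,\qquad\eta^{r/2}\le N^{-6}.\tag{3.1}$$

**Lemma 5.** *Let $B\ge N^{1/3}/2$, and let $\gamma\in\mathbb R^k$ be $(Z,B)$-Diophantine with $k\le2d$. Put $\varpi(b)=(b/B,\{b\gamma\})$. Let $\Xi$ be a real polynomial of degree at most $s$ satisfying*
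$$\Delta\ll|\nabla^r\Xi|\ll N^4$$
*on a box $\mathcal B\subset[0,2]\times[0,1)^k$, where $1\le\Delta\le N$. If $\vartheta$ is 1-bounded with period $q\le\eta^{-1/2}$, then*
$$\sum_{b:\ \varpi(b)\in\mathcal B}\vartheta(b)\,e(\Xi(\varpi(b)))\ll_{d,r,s}B\Delta^{-c_r}\log N .$$

It is essential that the exponent does not depend on $s$.

*Proof.* Fix a finite grid in $(0,1)^{k+1}$ on which no nonzero form of degree $r$ vanishes identically. For each grid point $v$, (2.4) gives an integer $b_v$ with $\varpi(b_v)=\eta v+O(\eta^2)$. Put $v'=q\varpi(b_v)$ and $J=1/(q\eta)\ge\eta^{-1/2}$. By equivalence of norms on forms of degree $r$,
$$\max_v|\partial_{v'}^r\Xi|\asymp J^{-r}|\nabla^r\Xi|$$
at every point. Partition $\mathcal B$ into sets $\mathcal B_v$ according to the first $v$ attaining the maximum.

Fix $v$. Cut the integers of $[0,2B]$ into $O(B/J)$ progressions of difference $qb_v\ll B/J$ and length at most $J$. On each of them $\vartheta$ is constant, and each fractional part wraps around $O(1)$ times. After $O(1)$ further cuts, $\varpi$ therefore has the form $\varpi_0+jv'$ on each piece.

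On such a line, $\mathcal B_v$ is described by boundedly many polynomial inequalities of degree at most $2s$. It therefore splits into $O_s(\log N)$ intervals on each of which $f(j)=\Xi(\varpi_0+jv')$ satisfies $\lambda\le|f^{(r)}|\le2\lambda$, where
$$\Delta J^{-r}\ll\lambda\ll N^4J^{-r}\le N^{-2}.$$
By Lemma 4 each interval contributes $O(J\Delta^{-c_r})$. ∎

## 4. The structure theorem

**Proposition 6.** *For $0<\kappa\le1/100$ there are $K=K(d,\kappa)$ and $c=c(d,\kappa)\in(0,\kappa)$ with the following property. If $g\in C^K$ and $N$ is large, every $F\in\mathcal F$ decomposes on $(N,2N]$ as $F=F_0+F_1+F_2$, where*
$$F_0(n)+F_1(n)=\sum_j\theta_j1_{\mathcal P_j}(n)\,\Pi_j(n)\,n^{it_j}$$
*and $F_0$ consists of the terms with $t_j=0$. Moreover:*

1. *The $\mathcal P_j\subset(N,2N]$ are progressions, all with the same difference $q$, and $|\mathcal P_j|\ge N^{1-\kappa}$.*
2. *We have $\theta_j\ge0$ and $\sum_j\theta_j1_{\mathcal P_j}\le2$. In particular, $\sum_j\theta_j\ll N^\kappa$.*
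3. *Each $\Pi_j$ is 1-bounded and has a period $q_j\le N^\kappa$ divisible by $q$.*
4. *Either $t_j=0$ or $N^{1+c}/|\mathcal P_j|\le|t_j|\le N^5$.*
5. *We have $\|F_1\|_I+\|F_2\|_*\le N^{-c}$.*

*Proof.* **Step 1: separating the resonances.** Choose
$$\kappa/2=\upsilon_{d+1}>\upsilon_d>\dots>\upsilon_0>0,$$
each sufficiently small in terms of $d$ and the preceding one. Take $K\ge d+2/\upsilon_0$.

Let $\mathcal V_i\subset\mathbb Q^d$ be spanned by the integer vectors $l$ with $|l|\le N^{\upsilon_i}$ and $\|l\cdot\alpha\|\le N^{\upsilon_i-1}$. These $d+2$ spaces are nested, so $\mathcal V_i=\mathcal V_{i+1}$ for some $i\le d$. Put
$$R=N^{\upsilon_i},\qquad Y=N^{\upsilon_{i+1}/2},\qquad Z=Y^{1/(2d+2)},$$
and choose $\eta$ and $r$ as in (3.1).

The integer $r$ depends only on $d$ and $\upsilon_{i+1}$. The exponents $C,C_0,\dots,C_3$ below depend only on $d$ and $r$. By the choice of $\upsilon_i$, we may therefore assume that each of the finitely many quantities $R^{O_{d,r}(1)}$ that occur is at most $\eta^{-1/10}$.

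Choose a basis of $\mathcal V_i$ among its defining vectors, and complete it to a basis of $\mathbb Q^d$ with $d'$ coordinate vectors. Let $\mathsf A$ be the matrix with these rows, and put $q=|\det\mathsf A|\ll R^d$. Let $\beta'\in\mathbb R^{d'}$ consist of the corresponding coordinates of $\alpha$, and put $\beta=\beta'/q$.

The remaining entries of $\mathsf A\alpha$ lie within $R/N$ of integers, and $q\mathsf A^{-1}$ is an integer matrix. Hence
$$\alpha=\mathsf U\beta+k_0/q+\sigma/N,\qquad|\mathsf U|,|\sigma|\ll R^d,$$
with $\mathsf U$ an integer matrix and $k_0\in\mathbb Z^d$.

No nonzero combination of the chosen coordinate vectors lies in $\mathcal V_{i+1}$. So for $0<|l|\le Y$ we have $\|l\cdot\beta\|\ge\|l\cdot\beta'\|/q\ge Y^2/(qN)$. Thus $\beta$ is $(Y,N)$-Diophantine.

**Step 2: local polynomial phases.** Put $\pi(n)=(n/N,\{n\beta\})$, with coordinates $(\tau,u)\in(1,2]\times[0,1)^{d'}$. Fix a class $a_0$ modulo $q$. On that class, $x+n\alpha=\mathsf a(\pi(n))+k(n)$, where
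$$\mathsf a(\tau,u)=x+a_0k_0/q+\sigma\tau+\mathsf Uu,\qquad k(n)=\mathsf U\lfloor n\beta\rfloor+(n-a_0)k_0/q\in\mathbb Z^d .$$
Both $n=N\tau$ and $\lfloor n\beta\rfloor=N\tau\beta-u$ are linear in $(\tau,u)$.

Apply Lemma 1 with $H=N$ and $M=N^{\upsilon_0}\le R$. Then $|\nabla^j(\Psi\circ\mathsf a)|\ll_jN^3R^{(d+1)j}$.

Cut the $(\tau,u)$-domain into equal cubes of side $\asymp R^{-d-3}$. On each cube, at most one translate of $V$ contributes to (2.2), and its value is constant up to $O(1/R)$. Replace $\Psi\circ\mathsf a$ by its Taylor polynomial of degree $s=r+\lceil2/\upsilon_i\rceil$. The error is $O(N^3R^{-2s})=O(1/N)$. Thus, for $n\equiv a_0\ (q)$ with $\pi(n)$ in the cube,
$$F(n)=\mathrm{const}\cdot e(P(\pi(n)))+O(1/R),\qquad\deg P\le s,\qquad|\nabla^rP|\le N^4,$$
where the constant is 1-bounded. The terms coming from $\mathcal Q$ are quadratic and do not affect $\nabla^rP$.

**Step 3: regularization.** Put $\Theta=\tau^r\partial_\tau^rP$. Cut each cube into equal subcubes $\mathcal B$ of side $\rho\asymp R^{-d-4}$. Call $\mathcal B$ *good* if each of
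$$|\nabla_u\nabla^{r-1}P|,\qquad|\Theta|,\qquad|\partial_\tau\Theta|$$
has supremum at most twice its infimum on $\mathcal B$.

The square of each of these functions is a polynomial $P_1$ of degree at most $2s$. Let $S$ be its supremum on the parent cube. By Markov's inequality, $P_1$ oscillates by $O(S/R)$ on a subcube. So a subcube on which the condition fails lies in $\{P_1\ll S/R\}$. By the Remez inequality [BG], this set has relative measure $O(R^{-1/(2s)})$.

By (2.4), the bad subcubes account for $O(NR^{-1/(2s)})$ integers in total. We put their contribution, and the errors of Step 2, into $F_2$.

There are at most $R^{C_0}$ pairs $(a_0,\mathcal B)$. Choose $\Delta=R^{C_1}\ge1/\rho$ with $\Delta^{-c_r/2}\le R^{-C_0-1}$. Call a quantity *negligible* if it is at most $N^{o(1)}\Delta^{-c_r/2}$. It suffices to decompose, with negligible errors,
$$F_{\mathcal B}(n)=1_{n\equiv a_0\,(q)}\,1_{\pi(n)\in\mathcal B}\,e(P(\pi(n)))$$
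for each good $\mathcal B$.

**Step 4: Type I and Type II criteria.** For $a\sim A$, put $B=N/A$ and $y=b/B$. Then $\pi(ab)=((a/A)y,\{ba\beta\})$. We claim that
$$|\nabla^rP|\gg\Delta\text{ on }\mathcal B\quad\Longrightarrow\quad\|F_{\mathcal B}\|_I\text{ is negligible.}\tag{4.1}$$
Test progressions of difference greater than $\eta^{-1/4}$ contribute negligibly, by the divisor bound. For the others, the congruence conditions give a weight in $b$ of period at most $\eta^{-1/2}$. Split $a$ dyadically and discard the exceptions in Lemma 2(a). Lemma 5, with $\gamma=a\beta$ and $\Xi(y,u)=P((a/A)y,u)$, then proves (4.1).

For Type II sums, Cauchy–Schwarz gives
$$\Big|\sum_{a\sim A}\sum_b\xi_a\zeta_bF_{\mathcal B}(ab)\Big|^2\le2B\sum_{a_1,a_2\sim A}\Big|\sum_bF_{\mathcal B}(a_1b)\overline{F_{\mathcal B}(a_2b)}\Big| .$$
The inner sum has the form in Lemma 5, with $\gamma=(a_1\beta,a_2\beta)$ and the difference phase
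$$\Xi(y,u_1,u_2)=P(\lambda_1y,u_1)-P(\lambda_2y,u_2),\qquad\lambda_i=a_i/A .$$
On the relevant box, $1/2<y<2$. By Lemmas 2(b) and 5, $\|F_{\mathcal B}\|_{II}$ is negligible provided that
$$|\nabla^r\Xi|\gg\Delta\text{ on this box whenever }|\lambda_1-\lambda_2|\ge1/\Delta.\tag{4.2}$$

**Step 5: the stretched cubes.** Suppose first that $|\nabla_u\nabla^{r-1}P|\ge\Delta$ throughout $\mathcal B$. Differentiation in $u_1$ kills the second term of $\Xi$, so (4.2) holds. Together with (4.1), this shows that $\|F_{\mathcal B}\|_*$ is negligible.

Otherwise, goodness gives
$$|\nabla_u\nabla^{r-1}P|\le2\Delta\quad\text{on }\mathcal B.\tag{4.3}$$
Markov's inequality in $\tau$ then gives $|\nabla_u\Theta|\ll\Delta/\rho$. Hence
$$\Theta(\tau,u_1)-\Theta(\tau,u_2)\ll\Delta\quad\text{on }\mathcal B.\tag{4.4}$$

Suppose next that $|\partial_\tau\Theta|\ge\Delta^3$ throughout $\mathcal B$. Then
$$|y^r\partial_y^r\Xi|=|\Theta(\lambda_1y,u_1)-\Theta(\lambda_2y,u_2)|\ge\tfrac12\Delta^3|\lambda_1-\lambda_2|-O(\Delta),$$
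which gives (4.2). Also $\sup|\Theta|\gg\Delta^3\rho\ge\Delta^2$, so goodness allows us to apply (4.1). Again $\|F_{\mathcal B}\|_*$ is negligible.

In both cases we put the contribution of $\mathcal B$ into $F_2$.

**Step 6: the remaining cubes.** Now (4.3) holds and $|\partial_\tau\Theta|\le2\Delta^3$. By (4.4), $\Theta=\Theta_0+O(\Delta^3)$ for a constant $\Theta_0\ll N^4$. Define $t$ by $(-1)^{r-1}(r-1)!\,t=2\pi\Theta_0$. Then
$$\Big|\nabla^r\Big(P-\frac t{2\pi}\log\tau\Big)\Big|\ll E\quad\text{on }\mathcal B,\tag{4.5}$$
with $E=\Delta^3$.

Let $C_2\ge4$ be a constant chosen below. If $|t|\le\Delta^{C_2}$, reset $t=0$ and $E=\Delta^{C_2}$. The bound (4.5) remains true.

Cut $\mathcal B$ into cubes $I\times U$ of side $\asymp1/E$. On each, $P-\frac t{2\pi}\log\tau$ is within $O(E^{1-r})$ of a polynomial $P'$ of degree less than $r$. Choose an $O(E^2)$-Lipschitz function $0\le V_U\le1$, supported inside $U$ and equal to 1 at distance more than $E^{-2}$ from its boundary. On $I\times U$, replace $F_{\mathcal B}$ by $(n/N)^{it}\psi1_{\mathcal P^*}$, where
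$$\psi(n)=\sum_kV_U(n\beta-k)\,e\big(P'(n/N,n\beta-k)\big),\qquad\mathcal P^*=\{n\equiv a_0\ (q):n/N\in I\}.$$
By (2.4), the total $\ell^1$ error is $O(N/E)$. Its seminorm is negligible by (2.3).

Apply Lemma 3 with $D=E^{d+4}$ to each of the $O(E^{d+1})$ cubes. Let $S_{\mathcal B}$ be the sum of all the resulting terms $(n/N)^{it}\psi_j1_{\mathcal P_j}$. Then $\|F_{\mathcal B}-S_{\mathcal B}\|_{II}$ is negligible. If $t=0$, so is $\|F_{\mathcal B}-S_{\mathcal B}\|_I$.

Suppose $t\ne0$, so that $|t|>\Delta^{C_2}$ and $E=\Delta^3$. By (4.5) and (4.1), $\|F_{\mathcal B}\|_I$ is negligible. We show that $\|S_{\mathcal B}\|_I$ is negligible too.

The sum $S_{\mathcal B}$ has at most $\Delta^{C_3}$ terms, each with $|\mathcal P_j|\ge N\Delta^{-C_3}$, where $C_3$ does not depend on $C_2$. Consider one term and a test progression of difference $q''$. If $q''>N^{1/100}$, use the divisor bound. Otherwise split $b$ into classes modulo $q_jq''$, and put $J=B/(q_jq'')\ge N^{1/4}$. Along a class, the $r$-th derivative of $t\log b$ has size $\asymp|t|J^{-r}\ll1/N$. By Lemma 4, the Type I seminorm of the term is at most
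$$N^{o(1)}\big(|t|^{-c_r}+N^{-c_r}+N^{-1/100}\big).$$
Taking $C_2=(C_3+4)/c_r$ makes $\|S_{\mathcal B}\|_I$ negligible. It also ensures $|t|\ge\Delta N/|\mathcal P_j|$.

**Step 7: conclusion.** By (2.4), each average satisfies $|\psi_j|\le2|U|$. Put $\theta_j=2|U|$, and absorb $\psi_j/\theta_j$ and the constant factors into $\Pi_j$.

For fixed $n$, the sets $U$ belonging to terms with $n\in\mathcal P_j$ are disjoint. This gives property 2. Properties 1 and 3 hold because $D^C=R^{O_{d,r}(1)}\le N^\kappa$. The total of all errors is at most $N^{o(1)}R^{-1/(2s)}$. Properties 4 and 5 follow on taking $c$ small enough for each of the $d+1$ possible values of $i$. ∎

## 5. Sieve weights

We use the fundamental lemma of the sieve [IK, Lemma 6.3]. For $\ell\ge2$ it provides 1-bounded weights $\lambda_k$ such that, on any interval $I$ of length $N$,
$$\sum_{n\in I}\Big|\Lambda_z(n)-\frac{W(z)}{\varphi(W(z))}\sum_{k\mid n,\ k\le z^\ell}\lambda_k\Big|\ll e^{-\ell}N+z^\ell\log z.\tag{5.1}$$

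**Lemma 7.** *Take the decomposition of Proposition 6. Let $\chi$ be 1-bounded with period $q_*\le N^{c/4}$, and put $Q_j=q_*q_j$. For $n_0\in\mathbb Z$ and $\frac12\log^2N\le z\le\log^4N$,*
$$\sum_{n\sim N}\Lambda_z(n+n_0)\chi(n)F(n)=\sum_{t_j=0}\theta_j\sum_{n\in\mathcal P_j}\nu_{Q_j}(n+n_0)\chi(n)\Pi_j(n)+O\Big(\frac N{\log N}\Big).$$

*Proof.* The function $F-F_0$ is bounded, and its sum over any progression is $O(N^{1-c})$ by property 5. Apply (5.1) with $z^\ell=N^{c/4}$ and split into classes modulo $q_*$. This allows us to replace $F$ by $F_0$.

Each class modulo $q_*q_j$ that meets $\mathcal P_j$ has at least $N^{1/2}$ elements there. By the fundamental lemma, the mean of $\Lambda_z(n+n_0)$ on it is $\nu_{(Q_j,W(z))}(n+n_0)+O(1/\log N)$.

It remains to replace $\nu_{(Q_j,W(z))}$ by $\nu_{Q_j}$. Both are $O(\log\log N)$, and
$$\sum_{p\mid Q_j,\ p>z}\frac1p\ll\frac1{\log N\,\log\log N}.$$
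So they differ by $O(1/\log N)$ unless $n+n_0$ is divisible by one of these primes. If $p\nmid q$, this happens for a proportion $O(1/p)$ of $\mathcal P_j$. The primes $p\mid q$ are the same for all $j$, and by property 2 each affects a total weight $O(N/p)$. The total error is $O(N/\log N)$. ∎

**Lemma 8.** *If $g\in C^{K(d,1/100)}$ and $2\le w\le\log^2N$, then*
$$\sum_{n\sim N}\big(\Lambda_{\log^2N}(n)-\Lambda_w(n)\big)F(n)\ll Nw^{-1/4}.$$

*Proof.* Put $z_0=\log^2N$ and $z_{i+1}=\max(\sqrt{z_i},w)$, stopping at $w$. Let $H=\lceil\exp(z_i^{1/4})\rceil=N^{o(1)}$. Cut $(N,2N]$ into translates of $(H,2H]$ and a remainder of length less than $H$.

Since $\mathcal F$ is closed under shifts, Lemma 7 applies at scale $H$ to each translate, with $\chi=1$. Its main term is the same for $z=z_i$ and $z=z_{i+1}$. Hence
$$\sum_{n\sim N}(\Lambda_{z_i}-\Lambda_{z_{i+1}})F\ll Nz_i^{-1/4}.$$
For bounded $z_i$ this estimate is trivial. Sum over $i$. ∎

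**Lemma 9.** *There is $c_0=c_0(d)>0$ with the following property. If $g\in C^{9d+2}$ and $\chi$ is a real primitive character of conductor $q_*\le N$, then*
$$\sum_{n\sim N}\chi(n)F(n)\ll Nq_*^{-c_0}.$$

*Proof.* We may assume that $q_*$ is large. Put $k=6d+2$ and $J=\lfloor q_*^{1/(16d+2^{k+2})}\rfloor$. By Dirichlet's theorem there is $1\le n_*\le J^{4d}$ with $n_*\alpha$ within $J^{-4}$ of $\mathbb Z^d$.

Apply Lemma 1 with $M=J$ and $H=J^{4d+1}$, followed by Taylor's theorem with remainder $O(H^3J^{-2k})=O(1/J)$. For every $n$ this gives
$$F(n+jn_*)=c_ne(P_n(j))+O(1/J)\qquad(1\le j\le J),$$
with $|c_n|\le1$ and $\deg P_n<k$.

Averaging over these shifts costs $O(N/J+Jn_*)$. It therefore suffices to bound the mean, over $n$ modulo $q_*$, of
$$A_n=\sup_{\deg P<k}\Big|\frac1J\sum_{j\le J}\chi(n+jn_*)e(P(j))\Big| .$$
Differencing $k$ times gives
$$A_n^{2^k}\ll J^{-k-1}\sum_{j,\mathbf u}\ \prod_{\omega\in\{0,1\}^k}\chi\big(n+n_*(j+\omega\cdot\mathbf u)\big),$$
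where the sum is over $(j,\mathbf u)\in\mathbb Z^{1+k}$ with all $j+\omega\cdot\mathbf u\in[1,J]$.

Apart from $O(J^k)$ terms, the integer $n_*\prod_{\omega\ne0}\omega\cdot\mathbf u$ is nonzero and $O(q_*^{1/4})$. Modulo any prime not dividing it, the polynomial $\prod_\omega(n+n_*(j+\omega\cdot\mathbf u))$ in $n$ has a simple root. The conductor $q_*$ is squarefree apart from a factor dividing 8. By Weil's bound and the Chinese remainder theorem, each such term has mean $O(q_*^{-3/8+o(1)})$.

Thus $A_n^{2^k}$ has mean $O(1/J)$, and Hölder's inequality finishes the proof. ∎

## 6. Proofs of Theorems A and C

Fix $\kappa>0$ below a small absolute constant. We use two unconditional facts about $L$-functions of modulus at most $N^{2\kappa}$, up to height $N^6$.

* **Zero-free region** (Vinogradov–Korobov and Landau–Page; see [P, (3.8)]). For large $N$, all zeros satisfy $\operatorname{Re}s\le1-c_1/(\kappa\log N)$, with $c_1>0$ absolute. Among primitive characters there is at most one exception. It is a simple real zero $\beta_*$ belonging to a real character $\chi_*$, whose conductor we call $q_*$.

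* **Log-free density** (Pintz [P, Corollary 2]). For small fixed $\varepsilon_0>0$, $\sigma>1-\varepsilon_0^3$ and $H\ge3$, the $L$-functions modulo $Q$ have in total $O_{\varepsilon_0}\big((Q^4H^{2\varepsilon_0})^{(1+\varepsilon_0)(1-\sigma)}\big)$ zeros with real part at least $\sigma$ and height at most $H$. In our range this is $O(N^{(1-\sigma)/2})$ for $\sigma\ge1-10\kappa$, with an absolute constant.

**Lemma 10.** *Let $Q\le N^{2\kappa}$, $(a,Q)=1$ and $|t|\le N^5$. Let $I\subset(N,2N]$ be an interval of length at least $N^{1-2\kappa}$. For $N$ large in terms of $\kappa$,*
$$\sum_{\substack{n\in I\\ n\equiv a\,(Q)}}\Lambda(n)n^{it}=\frac1{\varphi(Q)}\int_Iy^{it}\big(1-1_{q_*\mid Q}\,\chi_*(a)y^{\beta_*-1}\big)\,dy+O\Big(\frac{\varepsilon|I|}{\varphi(Q)}\Big),$$
*where $\varepsilon=e^{-c_1/(2\kappa)}$ and the implied constant is absolute. The exceptional term is omitted if there is no exceptional zero. Under (Z), if $9\kappa<1-\sigma_0$, it is absent and we may take $\varepsilon=N^{-\kappa/2}$.*

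*Proof.* Replace $1_I$ by a smooth minorant with transitions of length $N^{1-5\kappa}$. This costs $O(N^{1-5\kappa}\log N)$. The Mellin transform $\mathcal M$ of the minorant satisfies, for $0\le\sigma\le1$ and every $j$,
$$\mathcal M(\sigma+iv)\ll|I|N^{\sigma-1},\qquad\mathcal M(\sigma+iv)\ll_jN(N^{5\kappa}/|v|)^j .$$

Expand in characters and apply the explicit formula. The pole and the exceptional zero give the main terms. Every other nontrivial zero $\varrho$ contributes at most $|\mathcal M(\varrho+it)|/\varphi(Q)$.

Zeros with $|\operatorname{Im}\varrho+t|>N^{6\kappa}$ contribute $O(1)$ in total. There are $O(N^{8\kappa}\log N)$ others. Among these, the zeros with $\operatorname{Re}\varrho\le1-9\kappa$ contribute $O(N^{-\kappa/2}|I|/\varphi(Q))$. Under (Z) this accounts for all of them. Unconditionally, the remaining nonexceptional zeros satisfy
$$\sum_\varrho N^{\operatorname{Re}\varrho-1}\ll\sum_{j\ge c_1/\kappa-1}e^{-j}e^{j/2}\ll e^{-c_1/(2\kappa)}.\qquad∎$$

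### Proof of Theorem A

Let $g$ be $C^\infty$, and put $c=c(d,\kappa)$ and $z=\log^2N$. We choose a decomposition of $F$ according to the exceptional zero.

* If there is none, apply Proposition 6 with parameter $\kappa$. Put $Q_j=q_j$ and $\delta=0$.
* If $q_*>N^{c/4}$, apply it with parameter $c/4$ instead. Then $q_*$ divides no $q_j$. Put $Q_j=q_j$ and $\delta=0$.
* If $q_*\le N^{c/4}$, apply it with parameter $\kappa$. Put $Q_j=q_*q_j$ and $\delta=N^{\beta_*-1}$. Note that $y^{\beta_*-1}=\delta+O(1/\log N)$ on $(N,2N]$.

By (2.3), $F_2$ contributes $o(N)$ to $\sum\Lambda F$. Apply Lemma 10 on each reduced class modulo $Q_j$ in $\mathcal P_j$. The other classes contribute $O(\log^2N)$ for each $j$. If $t_j\ne0$, the integral in Lemma 10 is $O(N/|t_j|)=o(|I|)$, by property 4.

The mean of $\nu_{Q_j}$ on a class modulo $q$ is the value of $\nu_q$ on that class. Property 2 therefore gives, with absolute constants,
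$$\sum_j\theta_j\sum_{n\in\mathcal P_j}\nu_{Q_j}(n)\ll\sum_{n\sim N}\nu_q(n)\ll N .$$
Summing the errors from Lemma 10, we obtain
$$\sum_{n\sim N}\Lambda F=\sum_{t_j=0}\theta_j\sum_{n\in\mathcal P_j}\nu_{Q_j}(1-\delta\chi_*)\Pi_j+O(\varepsilon N)+o(N).$$
Lemma 7, used with $\chi=1$ and in the third case also with $\chi=\chi_*$, turns this into
$$\sum_{n\sim N}\Lambda F=\sum_{n\sim N}\Lambda_zF-\delta\sum_{n\sim N}\Lambda_z\chi_*F+O(\varepsilon N)+o(N).\tag{6.1}$$

If $\delta\le\varepsilon$, the exceptional term is $O(\varepsilon N)$. Otherwise $1-\beta_*\ll_\kappa1/\log N$, and Siegel's theorem shows that $q_*$ exceeds every fixed power of $z$ once $N$ is large.

In that case apply (5.1) with a fixed $\ell$ such that $e^{-\ell}\le\varepsilon$. Expand each condition $k\mid n$ in additive characters. Since $\mathcal F$ is closed under multiplication by linear phases, Lemma 9 gives
$$\sum_{n\sim N}\Lambda_z\chi_*F=O(\varepsilon N)+O(z^{\ell+1}Nq_*^{-c_0})+o(N)=O(\varepsilon N)+o(N).$$

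The constants in $O(\varepsilon N)$ are absolute, and $\varepsilon\to0$ as $\kappa\to0$. Hence $\sum_{n\sim N}(\Lambda-\Lambda_z)F=o(N)$, uniformly over $\mathcal F$. By Lemma 8,
$$\limsup_{N\to\infty}\ \sup_{F\in\mathcal F}\frac1N\Big|\sum_{n\sim N}(\Lambda-\Lambda_w)F\Big|\ll w^{-1/4}.\tag{6.2}$$
Dyadic summation proves Theorem A for the functions (2.1). Since $\Lambda$ and $\Lambda_w$ are nonnegative with mean 1, uniform approximation extends it to $C(X)$. ∎

### Proof of Theorem C

Under (Z), fix one admissible $\kappa$ with $9\kappa<1-\sigma_0$. Then (6.1) holds with $\delta=0$ and $\varepsilon=N^{-\kappa/2}$. So (6.2) requires only $K=\max(K(d,\kappa),K(d,1/100))$ derivatives. The deduction of Corollary B in §7 uses only that $h$ is $C^1$.

For the Möbius function, (Z) and Littlewood's classical argument give
$$1/L(s,\chi)\ll_\epsilon\big(Q(2+|\operatorname{Im}s|)\big)^\epsilon\qquad(\operatorname{Re}s\ge\sigma_0+\epsilon)$$
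for every character $\chi$ modulo $Q$. Perron's formula then gives
$$\sum_{n\in I,\ n\equiv a\,(Q)}\mu(n)n^{it}\ll_\epsilon N^{\sigma_0+\epsilon}$$
for intervals $I\subset(N,2N]$, $Q\le N^\kappa$ and $|t|\le N^5$. For a class that is not reduced, first extract the factor $(a,Q)$ from $n$.

By Proposition 6 and (2.3),
$$\sum_{n\sim N}\mu(n)F(n)\ll N^{1-c+o(1)}+N^{2\kappa+\sigma_0+\epsilon}.$$
This gives the power saving on the span of the functions (2.1). Sarnak's conjecture for $T$ follows by density. ∎

## 7. Proof of Corollary B

We use Furstenberg's theorem [F]: a compact group extension of a uniquely ergodic system is uniquely ergodic if the Haar lift of the base measure is ergodic. A function has *vertical frequency* $\xi$ if translating by $y$ in the fibre multiplies it by $e(\xi\cdot y)$.

**(a)** Let $T$ be uniquely ergodic, so that the base rotation is minimal. Suppose that some power $T^W$ is not ergodic. Then $T$ has an eigenfunction $f$ whose eigenvalue is a $W$-th root of unity other than 1.

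Eigenvalues are simple and vertical translations commute with $T$, so $f$ has a vertical frequency $\xi$. Since $f^W$ is a nonzero constant, $\xi=0$. But a minimal rotation of a torus has no such eigenvalue. Hence every power of $T$ is ergodic, and so uniquely ergodic.

It follows that, for fixed $w$, the averages $\frac1N\sum_{n\le N}\Lambda_w(n)f(T^n\mathbf x)$ converge uniformly to $\int f$ for every $f\in C(X)$. Now apply Theorem A and discard the higher prime powers.

**(b)** By (a) and Furstenberg's theorem, it suffices to prove that $T$ is ergodic. Let $\Sigma_v$ be left translation by $(v,0)$. By the group law, $T^n\Sigma_{v/n}\mathbf x$ and $\Sigma_{v/n}T^n\mathbf x$ differ by the vertical translation
$$\mathcal Sv+\sum_{j<n}\big(h_0(x+j\alpha+v/n)-h_0(x+j\alpha)\big).$$
This tends to $\mathcal Sv$ uniformly, because $Dh_0$ is continuous with mean zero and the base rotation is uniquely ergodic.

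Let $f\in L^2(X)$ be nonzero and invariant, with vertical frequency $\xi$. Then
$$f\circ\Sigma_{v/n}=e\big(\xi\cdot\mathcal Sv+o(1)\big)\,f\circ\Sigma_{v/n}\circ T^n .$$
Both $f\circ\Sigma_{v/n}$ and $f\circ\Sigma_{v/n}\circ T^n$ tend to $f$ in $L^2$. Hence $e(\xi\cdot\mathcal Sv)=1$ for all $v$. Since $\mathcal S$ is onto, $\xi=0$, and so $f$ is constant. Decomposing an arbitrary invariant function into vertical frequencies proves ergodicity.

On $\mathbb T^2$, the shear is multiplication by the degree of $h$. In the Heisenberg case, $\mathcal Sv=\mathsf Lv+2(\alpha_1v_2-\alpha_2v_1)$. This is a nonzero linear form, because $\mathsf L$ is integral and $\alpha_1$ is irrational. ∎

## References

[BL] V. Bergelson, A. Leibman, *Distribution of values of bounded generalized polynomials*, Acta Math. 198 (2007).

[BG] Yu. Brudnyi, M. Ganzburg, *On an extremal problem for polynomials in $n$ variables*, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

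[dF] A. de Faveri, *Möbius disjointness for $C^{1+\varepsilon}$ skew products*, arXiv:2002.01076.

[FH] N. Frantzikinakis, B. Host, *The logarithmic Sarnak conjecture for ergodic weights*, Ann. of Math. 187 (2018).

[F] H. Furstenberg, *Strict ergodicity and transformation of the torus*, Amer. J. Math. 83 (1961).

[GT1] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).

[GT2] B. Green, T. Tao, *The Möbius function is strongly orthogonal to nilsequences*, Ann. of Math. 175 (2012).

[HTX] W. Huang, M. Tan, L. Xu, *Almost countable spectrum and logarithmic Sarnak conjecture*, arXiv:2511.04419.

[HWY] W. Huang, Z. Wang, X. Ye, *Measure complexity and Möbius disjointness*, arXiv:1707.06345.

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[K] A. Kanigowski, *Prime orbits for some smooth flows on $\mathbb T^2$*, arXiv:2005.09403.

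[KLR] A. Kanigowski, M. Lemańczyk, M. Radziwiłł, *Prime number theorem for analytic skew products*, Ann. of Math. 199 (2024); arXiv:2004.01125.

[LW] M. Litman, Z. Wang, *Möbius disjointness for skew products on the Heisenberg nilmanifold*, arXiv:1707.07748.

[L] B. Liu, *Improved zero-free half-planes for the quasi-Riemann hypothesis*, arXiv:2610.12234.

[LS] J. Liu, P. Sarnak, *The Möbius function and distal flows*, Duke Math. J. 164 (2015).

[MS] K. Matomäki, X. Shao, *Discorrelation between primes in short intervals and polynomial phases*, arXiv:1902.04708.

[O] OpenAI, *The Quasi-Riemann Hypothesis*, preprint, 30 September 2026.

[P] J. Pintz, *Some new density theorems for Dirichlet $L$-functions*, Banach Center Publ. 118 (2019); arXiv:1804.05552.

[TT] T. Tao, J. Teräväinen, *Quantitative bounds for Gowers uniformity of the Möbius and von Mangoldt functions*, arXiv:2107.02158.

[W] Z. Wang, *Möbius disjointness for analytic skew products*, Invent. Math. 209 (2017).
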